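\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\addtocounter{section}{-1}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmAp}{Theorem A'}
\newtheorem*{CorB}{Corollary B}
\newtheorem*{CorC}{Corollary C}
\newtheorem*{CorD}{Corollary D}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Example}[Thm]{Example}
\newtheorem{Remark}[Thm]{Remark}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
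\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Brolin's Theorem for $(1,1)$ currents in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic self-map of $\PP^k$ of degree $d\ge2$. We give an asymptotic formula for $d^{-n}f^{n*}S$, with a uniform exponential error, valid for every positive closed $(1,1)$ current $S$ of unit mass. It yields a necessary and sufficient condition for convergence to the Green current and a classification of the totally invariant currents.
\end{abstract}

\maketitle

\section{Introduction}

Under the iterates of a rational map of degree $d\ge2$, the preimages of all but at most two points of $\PP^1$ equidistribute towards the same measure. This is due to Brolin~\cite{Br} for polynomials, and to Lyubich~\cite{Ly} and Freire, Lopes and Ma\~n\'e~\cite{FLM} in general. For a holomorphic map $f:\PP^k\to\PP^k$ of algebraic degree $d\ge2$, the corresponding problem is to describe the sequence
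\[
S_n:=d^{-n}f^{n*}S,
\]
where $S$ is a \emph{current}, by which we always mean a positive closed $(1,1)$ current of mass one. If $S$ is smooth, $S_n$ tends to the Green current $T$. For $k=2$, Favre and Jonsson~\cite[Theorem~A]{FJ1} proved that $S_n\to T$ whenever $S$ charges no totally invariant line and has bounded potential near a finite set $\cE_2$. They conjectured that $S_n$ has a limit for every $S$.

We determine the behavior of $S_n$ for all $k$, $f$ and $S$. Let $F$ be a homogeneous lift of $f$ to $\C^{k+1}$. Let $\cP$ be the set of plurisubharmonic (psh) functions $U\not\equiv-\infty$ on $\C^{k+1}$ with $U(\lambda z)=U(z)+\log|\lambda|$. Every current has a potential in $\cP$, unique up to a constant, and $G=\lim d^{-n}\log|F^n|$ is a potential of $T$. Given linear coordinates $z_0,\dots,z_k$ and $x\in\R^{k+1}$, put
\[
\psi_U(x)=\max\{U(z):|z_i|\le e^{x_i}\text{ for all }i\},\qquad
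\Psi_U(x)=\lim_{t\to+\infty}t^{-1}\psi_U(tx).
\]
Up to normalization, the values of $\Psi_U$ are the Kiselman numbers~\cite{Ki} of $U$. A permutation $\sigma$ of $\{0,\dots,k\}$ acts on vectors by $\sigma x=(x_{\sigma(0)},\dots,x_{\sigma(k)})$.

\begin{ThmA}
Let $f:\PP^k\to\PP^k$ be holomorphic of degree $d\ge2$. There exist linear coordinates on $\C^{k+1}$, a permutation $\sigma$, a map $\bG=(G_0,\dots,G_k)$ with
\[
G_i\in\cP,\qquad \max_iG_i=G,\qquad \bG\circ F=d\,\sigma\bG,
\]
and constants $C>0$, $\theta\in(0,1)$ such that, for all $U\in\cP$ and $n\ge0$,
\begin{equation}\label{main}
\bigl\|d^{-n}U\circ F^n-d^{-n}\psi_U(d^n\sigma^n\bG)\bigr\|_{L^1(\{|z|<1\})}\le C\theta^n.
\end{equation}
In particular, let $S$ be any current, with potential $U$. Along the residue class of $l$ modulo the order of $\sigma$, the sequence $S_n$ converges to the current with potential $\Psi_U(\sigma^l\bG)$.
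\end{ThmA}

We keep these coordinates for the rest of the introduction. Write $\nu(\Lambda,S)$ for the Lelong number of $S$ at a generic point of $\Lambda$.

\begin{ThmAp}
There is a family $\cE$ of at most $k+1$ pairwise disjoint proper coordinate subspaces of $\PP^k$, permuted by $f^{-1}$, such that for every current $S$ the following are equivalent:
\begin{itemize}
\item[(1)] $S_n\to T$;
\item[(2)] $\nu(\Lambda,S)=0$ for all $\Lambda\in\cE$.
\end{itemize}
\end{ThmAp}

\begin{CorB}
For every hypersurface $V$, the currents $(d^n\deg V)^{-1}f^{n*}[V]$ converge along each residue class modulo the order of $\sigma$, with error $O(\theta^n)$ on $C^2$ test forms. The whole sequence tends to $T$ if and only if $V$ contains no member of $\cE$.
\end{CorB}

\begin{CorC}
We have $S_n\to T$ for all currents $S$ if and only if no iterate of $F$ descends to a self-map of a linear quotient $\C^{k+1}/W$ with $0\ne W\ne\C^{k+1}$.
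\end{CorC}

The conjecture of Favre and Jonsson~\cite[Conjecture~D]{FJ1} cannot hold literally, since $[z_1^d:z_0^d:z_2^d]$ exchanges two lines. Theorem~A proves it, in every dimension, for an iterate of $f$ that does not depend on $S$. The next statement says exactly when no iterate is needed.

\begin{CorD}
There is a $\sigma$-invariant rational polyhedral convex cone $\cC\subset\R^{k+1}$ such that, for currents $S,S'$ with potentials $U,U'$:
\begin{itemize}
\item[(i)] $S_n-S'_n\to0$ if and only if $\Psi_U=\Psi_{U'}$ on $-\cC$;
\item[(ii)] $S_n$ converges if and only if $\Psi_U\circ\sigma=\Psi_U$ on $-\cC$.
\end{itemize}
Moreover, $f^*S=d\,S$ if and only if $S$ has a potential $\max_{\mu\in\Gamma}\sum_i\mu_iG_i$, where $\Gamma$ is a nonempty $\sigma$-invariant compact convex subset of the simplex $\{\mu_i\ge0,\ \sum\mu_i=1\}$.
\end{CorD}

Earlier work concerns convergence to $T$. Forn{\ae}ss and Sibony~\cite{FS} treated generic maps, and Russakovskii and Shiffman~\cite{RS} treated generic hyperplanes. In dimension two, the criterion of Theorem~A' is due to Favre and Jonsson~\cite{FJ1,FJ2}. In any dimension, Guedj~\cite{Gu} proved convergence when all Lelong numbers of $S$ vanish. Dinh and Sibony~\cite{DS} proved it when the potential is not identically $-\infty$ on any component of a certain totally invariant set, and Taflin~\cite{Ta} obtained exponential speed under conditions of this kind. The closest precursor of (2)$\Rightarrow$(1) is the theorem of Parra~\cite{Pa}, which gives a sufficient condition of the same shape for a finite family of totally invariant varieties. Very recently, Liu, Yang and You~\cite{LYY} proved exponential equidistribution, in any codimension, for cycles meeting the components of all totally invariant sets properly. In contrast, Theorem~A has no hypothesis on $S$, and identifies the limit when it is not $T$. We do not treat higher bidegrees, and our exponent $\theta$ is not explicit.

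The proof has two parts. The first is qualitative. The rate at which polynomials decay along a typical orbit defines a valuation, and we show that this valuation is \emph{monomial in linear coordinates}. Valuations were brought into this subject in~\cite{FJ2}, and totally invariant valuations play a central role in recent work of Yoshikawa~\cite{Yo}. Our statement is an analogue for valuations of the linearity of totally invariant subvarieties, a proof of which was presented by Luo and Meng~\cite{LM}. That proof rests on the vanishing of a residue for degree reasons, and ours on the vanishing of the trace of a differential form for the same reasons. Traces of forms were applied to endomorphisms by Kawakami and Totaro~\cite{KT}. We do not use the results of these papers in our proofs.

The second part is quantitative. As in~\cite{FJ1} and~\cite{Pa}, we bound the multiplicity of the Jacobian and deduce a volume estimate. The new point is to measure volume with the singular weight $e^{-2\sum G_i}$, which absorbs the ramification along the exceptional subspaces.

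Section~\ref{S:back} fixes notation, and Section~\ref{S:pluri} contains two lemmas from pluripotential theory. The valuations are constructed in Section~\ref{S:val} and shown to be monomial in Section~\ref{S:mono}. In Section~\ref{S:cone} we construct $\cC$, $\sigma$ and $\bG$. Sections~\ref{S:jac} and~\ref{S:vol} contain the quantitative estimates. The results above are proved in Section~\ref{S:proof}.

\section{Background and notation}\label{S:back}

We use sup norms, and write $\one=(1,\dots,1)$. For $a\in\R^{k+1}$ put
\[
e^az=(e^{a_i}z_i)_i,\qquad N_a(z)=\log|e^az|.
\]
The Jacobian determinant of a map $H$ is $JH$, Lebesgue measure is $dV$, and $Lh=d^{-1}h\circ F$. The letter $c$ denotes constants that may change from line to line.

We refer to~\cite{Ho} for basic facts on psh functions. The sets $\{U\in\cP:|\sup(U-G)|\le c\}$ are compact in $L^1_{\rm loc}$, and $L$ is continuous on $\cP$. Since $\sup(LU-G)=d^{-1}\sup(U-G)$, every sequence $(L^nU)$ is relatively compact. The function $\psi_U$ is convex, nondecreasing in each variable, and satisfies $\psi_U(x+t\one)=\psi_U(x)+t$. Hence it is $1$-Lipschitz. We have $\psi_U(-a)=\sup(U-N_a)$, which is continuous in $U$ by Hartogs' lemma.

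In given coordinates, the valuation with weights $a\in\R^{k+1}$ is
\[
v_a\Bigl(\sum c_\mu z^\mu\Bigr)=\min\{\langle\mu,a\rangle:c_\mu\ne0\}.
\]
A valuation is \emph{monomial} if it has this form in some linear coordinates. It is then determined by its values on linear forms, that is, by a weighted flag. Since two flags have a common basis, any two monomial valuations are monomial in the same coordinates. If $s$ is a homogeneous polynomial and $U=(\deg s)^{-1}\log|s|$, Cauchy's inequalities give
\begin{equation}\label{cauchy}
\psi_U(-a)=-v_a(s)/\deg s+O(1),\quad\text{uniformly in }a.
\end{equation}

A homogeneous polynomial self-map $H$ of $\C^{k+1}$ is \emph{nondegenerate} if $H^{-1}(0)=\{0\}$.

\begin{Lemma}\label{L:res}
Let $H$ be nondegenerate of degree $D$. Consider the pairs $a,a'\in\R^{k+1}$ such that $\sum a_i=\sum a_i'$ and $v_a(H_i)\ge Da'_i$ for all $i$. The maps $z\mapsto e^{Da'}H(e^{-a}z)$ lie in a compact set of nondegenerate maps. Consequently $|N_{Da'}\circ H-DN_a|\le c$, with $c$ independent of $a,a'$.
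\end{Lemma}

\begin{proof}
These maps have bounded coefficients. They all have the same nonzero resultant, because $\operatorname{Res}(BHA)=(\det B)^{D^k}(\det A)^{D^{k+1}}\operatorname{Res}H$ for linear maps $A,B$.
\end{proof}

\section{Two lemmas from pluripotential theory}\label{S:pluri}

Let $\Omega=\{G<0\}$, a bounded totally invariant neighborhood of the origin. The psh functions
\begin{equation}\label{jac}
\varphi_n:=d^{-n}\log|JF^n|=\sum_{l=0}^{n-1}d^{\,l-n}L^l\log|JF|
\end{equation}
form a bounded, hence relatively compact, sequence in $L^1_{\rm loc}$. The first lemma is a form of the volume estimates in~\cite{FS,FJ1,Gu}.

\begin{Lemma}\label{L:vol}
If $h\ge0$ is integrable on $\Omega$, then $\limsup_n(d^{-n}\log h\circ F^n+2\varphi_n)\le0$ almost everywhere on $\Omega$.
\end{Lemma}

\begin{proof}
We have $\int_\Omega (h\circ F^n)|JF^n|^2dV=d^{n(k+1)}\int_\Omega h\,dV$. So the series $\sum_nd^{-n(k+2)}(h\circ F^n)|JF^n|^2$ converges almost everywhere.
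\end{proof}

The second lemma says that the points of a fiber of $F$ become indistinguishable in the limit. For $U\in\cP$, the function $\widehat U(z)=\max\{U(z'):F(z')=F(z)\}$ again belongs to $\cP$.

\begin{Lemma}\label{L:sat}
For every $U\in\cP$ we have $L^n\widehat U-L^nU\to0$ in $L^1_{\rm loc}$.
\end{Lemma}

\begin{proof}
Regard $u_n=L^nU-G$ and $\hat u_n=L^n\widehat U-G$ as $T$-psh functions on $\PP^k$. Pass to a subsequence along which they converge, to $u\le\hat u$. Fix $M>0$. Let $h_n,\hat h_n,h,\hat h$ be the maxima of $u_n,\hat u_n,u,\hat u$ with $-M$, and let $\mu=(T+dd^ch)^k$. It suffices to show that $\hat h\le h$.

For each $N$, extracting a limit of $u_{n-N}$ shows that $h$ is the pull-back by $f^N$ of a bounded $d^{-N}T$-psh function. Thus $\mu=f^{N*}\mu_N$ for a measure $\mu_N$ that does not charge pluripolar sets. We may write $(h_n-h)^+=\chi_n\circ f^n$ with $\chi_n\ge0$. As $h$ is constant on the fibers of $f^{n+1}$, we have $(\hat h_n-h)^+\le(f_*\chi_n)\circ f^{n+1}$, where $f_*$ denotes summation over fibers. Therefore
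\[
\int(\hat h_n-h)^+d\mu\le d^{k(n+1)}\int f_*\chi_n\,d\mu_{n+1}=d^k\int(h_n-h)^+d\mu.
\]
The right side tends to zero, since the $h_n$ are uniformly bounded and $\limsup h_n\le h$ everywhere. Along a further subsequence, $\limsup\hat h_n\le h$ holds $\mu$-a.e. By~\cite{BT}, $\limsup\hat h_n=\hat h$ outside a pluripolar set, so $\hat h\le h$ holds $\mu$-a.e.

The domination principle~\cite[Corollary~2.5]{BEGZ} states that, for bounded $T$-psh functions, an inequality $\hat h\le h$ that holds a.e.\ for $(T+dd^ch)^k$ holds everywhere. This completes the proof.
\end{proof}

\section{Asymptotic valuations}\label{S:val}

Fix a countable algebraically closed field $\Bbbk\subset\C$ containing the coefficients of $F$, and let $R=\Bbbk[z_0,\dots,z_k]$. We consider valuations $v:R\setminus\{0\}\to\R$ that are trivial on $\Bbbk$. Such a valuation is \emph{homogeneous} if its value on a polynomial is the minimum of its values on the homogeneous components.

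We use multiplier ideals on affine space~\cite[Chapter~9]{La}. A polynomial $g$ lies in $\cJ(\fa^t)$ if and only if
\[
\ord_Eg+A(E)>t\ord_E\fa
\]
for all prime divisors $E$ on smooth birational models, where $A(E)$ is the log discrepancy. Equivalently, $|g|^2/|\fa|^{2t}$ is locally integrable on $\C^{k+1}$, where $|\fa|$ is the largest modulus of a finite set of generators. We write $A(v)\le\delta$ to mean that
\[
v(\cJ(\fa^t))\ge t\,v(\fa)-\delta
\]
for all homogeneous ideals $\fa\ne0$ and all rational $t\ge0$.

For homogeneous $s\in R$, let $e_i(s)(y)$ be the $i$th elementary symmetric function of the $d^{k+1}$ values of $s$ on $F^{-1}(y)$. Then $e_i(s)\in R$ is zero or homogeneous of degree $i\deg s/d$.

\begin{Def}\label{D:chain}
A \emph{chain} is a sequence $(v_j)_{j\ge0}$ of homogeneous valuations, positive on $z_0,\dots,z_k$, such that for all homogeneous $s$:
\begin{itemize}
\item[(i)] $v_{j+1}(s\circ F)=d\,v_j(s)$;
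\item[(ii)] $d\,v_j(e_i(s))\ge i\,v_{j+1}(s)$ for all $i$;
\item[(iii)] $A(v_j)\le A_j$ for a sequence $A_j=o(d^j)$.
\end{itemize}
\end{Def}

\begin{Prop}\label{P:chain}
Every sequence of integers $n\to\infty$ has a subsequence along which, for almost every $z\in\Omega$, the limits
\[
v_j(s)=-\lim_n\,(L^{n-j}\log|s|)(z),\qquad s\in R\setminus\{0\}\text{ homogeneous},\ j\ge0,
\]
exist and define a chain.
\end{Prop}

\begin{proof}
As $R$ is countable, we may assume that all the sequences $L^{n-j}\log|s|$ and $\varphi_{n-j}$ converge in $L^1_{\rm loc}$ and almost everywhere. For almost every $z$ the $v_j$ are finite. Extended by taking minima over homogeneous components, they are valuations. They satisfy (i), and $v_j(z_i)\ge-G(z)>0$.

Comparing the roots and coefficients of a monic polynomial gives
\[
\max_{F(z')=y}\log|s(z')|=\max_i i^{-1}\log|e_i(s)(y)|+O(1).
\]
So Lemma~\ref{L:sat} yields $v_{j+1}(s)=d\min_ii^{-1}v_j(e_i(s))$ almost everywhere, which proves (ii).

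Put $A_j=-\lim_n\varphi_{n-j}$. Applying Lemma~\ref{L:vol} to the countably many functions $|g|^2/|\fa|^{2t}$ with $g\in\cJ(\fa^t)$ homogeneous, we get $A(v_j)\le A_j(z)$ almost everywhere. The $A_j$ are bounded in $L^1(\Omega)$, so $\sum d^{-j}|A_j|<\infty$ almost everywhere. This proves (iii).
\end{proof}

The following result is the heart of the paper.

\begin{Thm}\label{T:mono}
Every valuation in a chain is monomial.
\end{Thm}

We prove it in the next section, after drawing a consequence.

\begin{Cor}\label{C:per}
There is an integer $r_0\ge1$, depending only on $f$, such that every chain has period $r_0$. All valuations in a chain have the same weights, up to order.
\end{Cor}

\begin{proof}
For $v$ monomial and $\lambda\in\R$, let $W_\lambda(v)\subset\C^{k+1}$ be the common zero set of the linear forms $\ell$ with $v(\ell)\ge\lambda$. Every nonconstant homogeneous $s$ with $v(s)\ge\lambda\deg s$ vanishes on $W_\lambda(v)$. Hence (i) gives $F(W_\lambda(v_{j+1}))\subset W_\lambda(v_j)$. If $v_{j+1}(\ell)\ge\lambda$, then all the $e_i(\ell)$ vanish on $W_\lambda(v_j)$ by (ii). Thus
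\[
F^{-1}W_\lambda(v_j)=W_\lambda(v_{j+1}).
\]
Comparing dimensions proves the assertion on weights.

It remains to show that, for each $p$, there are only finitely many $p$-dimensional subspaces $W$ such that all the sets $F^{-n}W$ are linear subspaces. Indeed, $F^{-1}$ then permutes these subspaces, and $r_0$ can be taken to be a common multiple of the orders of these permutations.

Let $X$ be the Zariski closure of their union. A point of the union has at most $d^{np}$ preimages under $F^n$. This is a closed condition, so it holds on $X$. Since $F$ is open, $F^{-1}X\subset X$. The decreasing sequence $F^{-n}X$ is stationary and $F$ is onto, so $F^{-1}X=X$. An irreducible component of $X$, of dimension $q$, is therefore a cone mapped onto itself by some $F^n$, with topological degree $d^{nq}$. Hence $q\le p$, and each $W$ is a component of $X$.
\end{proof}

\section{Asymptotic valuations are monomial}\label{S:mono}

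In this section we prove Theorem~\ref{T:mono}, working over $\Bbbk$. A shifted chain is a chain, so it is enough to treat $v=v_0$.

Choose linear coordinates such that $v$ agrees with $v_a$ on linear forms, where $a_i=v(z_i)>0$. Grade polynomials and forms both by degree and by weight, with $\deg z_i=\deg dz_i=1$ and $\wt z_i=\wt dz_i=a_i$. Let $\fp$ be the kernel of the homomorphism from $R$ to the domain $\bigoplus_\lambda\{v\ge\lambda\}/\{v>\lambda\}$ that sends each $z_i$ to its class. This prime ideal is spanned by the bihomogeneous polynomials $h$ with $v(h)>\wt h$, and it contains no linear form. If $\fp=0$, then $v=v_a$.

Suppose that $\fp\ne0$, and fix bihomogeneous generators $h_l$. Its zero set $Y$ is the cone over an irreducible projective variety of dimension $m\ge1$ and degree at least two. We shall find an $(m+1)$-form of degree $m$ on $Y$, and use the dynamics to approximate it by a polynomial form. This will be absurd, since a nonzero polynomial $(m+1)$-form has degree at least $m+1$.

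\subsection{A form of low degree}

\begin{Lemma}\label{L:form}
There is a nonzero bihomogeneous rational $(m+1)$-form $\eta$ of degree $m$ on $Y$ that is regular on every resolution of $Y$.
\end{Lemma}

\begin{proof}
Let $Z$ be a resolution of the projectivization of $Y$, and $B$ the pull-back of the hyperplane class. We claim that $H^0(Z,K_Z+mB)\ne0$. If $m=1$, this space has dimension $g(Z)-1+\deg B\ge1$. If $m>1$, a general $Z'\in|B|$ is smooth and irreducible, and maps birationally onto a variety of the same degree. By Kawamata--Viehweg vanishing, $H^1(Z,K_Z+(m-1)B)=0$. So sections of $K_{Z'}+(m-1)B$ lift, and the claim follows by induction.

A section defines a regular form of degree $m$ on the total space of $-B$, which is a resolution of $Y$. Locally this form is $g(x)\zeta^{m-1}d\zeta\wedge dx$, where $\zeta$ is the fiber coordinate. The top forms of degree $m$ that are regular on a resolution make up a finite-dimensional space, independent of the resolution. The torus that defines the weight grading acts on this space, and we take for $\eta$ an eigenvector.
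\end{proof}

Renumber the coordinates so that $z_0,\dots,z_m$ are algebraically independent on $Y$. A rational eigenfunction of a torus on an affine variety is a quotient of regular eigenfunctions. Hence
\[
\eta=(\Theta/Q)|_Y,\qquad \Theta=P\,dz_0\wedge\dots\wedge dz_m,
\]
with $P,Q\notin\fp$ bihomogeneous. Multiplying $P$ and $Q$ by a common factor, we may assume that $Q$ vanishes on the singular locus of $Y$. Replacing $(P,Q)$ by $(PQ,Q^2)$, we may also assume that $Q$ divides $P^2$. Put $\alpha=\wt\Theta$ and $\beta=\wt Q=v(Q)$. Note that $\deg\Theta=\deg Q+m$.

\subsection{Values of forms}

A \emph{test field} is a field $K\supset\Bbbk$ with a real valuation $\val$, trivial on $\Bbbk$, and $\Bbbk$-derivations $\partial_0,\dots,\partial_m$ such that $\val\partial_ig\ge\val g$ for all $g$. We evaluate regular $(m+1)$-forms at $K$-points by the rule
\[
(g\,dg_0\wedge\dots\wedge dg_m)(p)=g(p)\det\bigl(\partial_i(g_j(p))\bigr)\in K.
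\]
This rule is compatible with pull-backs, and the result has valuation at least $\val g(p)+\sum_j\val g_j(p)$.

\begin{Lemma}\label{L:est}
There is $\gamma\in(0,1)$ with the following property. Let $K$ be a test field, $\tau\ge0$, and $p\in K^{k+1}$ a point with $Q(p)\ne0$ and $\val p_i\ge\tau a_i$ for all $i$. Then
\[
\val\Theta(p)-\tau\alpha\ge\min\Bigl\{(1+\gamma)(\val Q(p)-\tau\beta),\ \gamma\min_l(\val h_l(p)-\tau\wt h_l)\Bigr\}.
\]
\end{Lemma}

The proof is given at the end of the section. Both entries of the minimum are nonnegative, so $\gamma$ may be decreased.

We next represent $v$ by a point. By Kaplansky's theorem~\cite{Ka}, the valued field $(\Bbbk(z),v)$ embeds over $\Bbbk$ in a field of Hahn series $K_0=\kappa((t^{\R}))$, with $\kappa\supset\Bbbk$ algebraically closed. The field $K_0$ is algebraically closed. Let $p_i$ be the image of $z_i$, and $p_i^\circ=c_it^{a_i}$ its leading term. The ideal of relations among the $p_i^\circ$ is $\fp$.

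A $\Bbbk$-derivation $\partial$ of $\kappa$ and an additive map $\ell:\R\to\kappa$ define a derivation
\[
\sum c_\lambda t^\lambda\mapsto\sum(\partial c_\lambda+\ell(\lambda)c_\lambda)t^\lambda
\]
of $K_0$ that does not decrease valuations. Since $p_0^\circ,\dots,p_m^\circ$ are algebraically independent, their logarithmic differentials
\[
(dc_j/c_j,\,1\otimes a_j)\in\Omega_{\kappa/\Bbbk}\oplus(\kappa\otimes_{\Q}\R),\qquad 0\le j\le m,
\]
are linearly independent over $\kappa$. So there are derivations of this type with $\partial_ip_j^\circ=\delta_{ij}p_j^\circ$ for $0\le i,j\le m$. They make $K_0$ a test field in which
\begin{equation}\label{exact}
\val\Theta(p)=\val\Theta(p^\circ)=\alpha.
\end{equation}
Lemma~\ref{L:est}, applied to $p^\circ\in Y(K_0)$ with $\tau=0$, gives $\alpha\ge(1+\gamma)\beta$. After decreasing $\gamma$, the three numbers
\[
\alpha'=\alpha-(1+\gamma)\beta,\qquad
\e=\gamma\min_l(v(h_l)-\wt h_l),\qquad \delta=\gamma\e/9
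\]
are therefore positive.

\subsection{Division and trace}

By Definition~\ref{D:chain}~(iii), we can fix $j$ such that $w=d^{-j}v_j$ satisfies $A(w)\le\delta$. Put $H=F^j$ and $D=d^j$. Then $w(s\circ H)=v(s)$ for all $s$.

\begin{Lemma}\label{L:div}
We have $H^*\Theta=(Q\circ H)\,\xi+\rho$, where $\xi$ and $\rho$ are homogeneous polynomial forms, $\deg\xi=Dm$, and $w(g)>\alpha$ for every coefficient $g$ of $\rho$.
\end{Lemma}

\begin{proof}
Let $s$ run over the finite set formed by the $z_i$ and the $h_l$. For a large integer $M$, let $\fb$ be the ideal generated by the powers $s^{\lceil M/v(s)\rceil}$, and put $M'=M+\max_sv(s)$. Then $v(\fb)\ge M$.

Let $E$ be a prime divisor on a smooth model of affine space, and put $\tau=\ord_E(H^*\fb)/M'$. Then $\ord_E(s\circ H)\ge\tau v(s)$ for each $s$. Take \'etale coordinates $x_0,\dots,x_k$ at the generic point of $E=\{x_0=0\}$. Any $m+1$ of the derivations $x_0\partial_{x_0},\partial_{x_1},\dots,\partial_{x_k}$ make $(\Bbbk(z),\ord_E)$ a test field, and Lemma~\ref{L:est} applies to the point $H(z)$.

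If $g$ is a coefficient of $H^*\Theta$, then $g\,dz_0\wedge\dots\wedge dz_k$ is, up to sign, the product of $H^*\Theta$ with $k-m$ of the $dz_i$. Evaluate this identity on all $k+1$ derivations and expand the determinant. We obtain
\begin{equation}\label{ineqE}
\ord_Eg+A(E)\ge\min\{(1+\gamma)\ord_E(Q\circ H)+\alpha'\tau,\ (\alpha+\e)\tau\}.
\end{equation}

Choose positive rationals $n_0/q$, $n_1/q$, $n_2/q$ slightly smaller than $1+\gamma$, $\alpha'/M'$, $(\alpha+\e)/M'$, and set $\fa_1=Q^{n_0}\fb^{n_1}$ and $\fa_2=\fb^{n_2}$. If $M$ is large and the approximations are close enough, then
\[
n_0/q\ge1+\gamma/2,\qquad v(\fa_1)/q\ge\alpha-\delta,\qquad v(\fa_2)/q\ge\alpha+\e-\delta.
\]
We have $\ord_Eg+A(E)>q^{-1}\ord_E(H^*\fa_1+H^*\fa_2)$ for every $E$. This follows from~\eqref{ineqE} when $\tau>0$, and from $A(E)>0$ when $\tau=0$. Musta\c{t}\u{a}'s summation theorem~\cite{Mu} states that $\cJ((\fa+\fa')^\lambda)\subset\sum_{\lambda_1+\lambda_2=\lambda}\cJ(\fa^{\lambda_1})\cJ(\fa'^{\lambda_2})$ for nonzero ideals on a smooth variety, the exponents being nonnegative rationals. Hence
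\[
g\in\sum_{0\le t\le1}\cJ\bigl((H^*\fa_1)^{t/q}\bigr)\,\cJ\bigl((H^*\fa_2)^{(1-t)/q}\bigr).
\]
If $t(1+\gamma/2)\ge1$, the first factor is contained in the ideal $(Q\circ H)$. Otherwise $1-t>\gamma/3$, and the value of $w$ on the product is at least $\alpha+(1-t)\e-3\delta>\alpha$. Thus $g\in(Q\circ H)+\{w>\alpha\}$. Both ideals are homogeneous, and the lemma follows on taking homogeneous components.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:mono}]
Under a finite surjective morphism of smooth varieties in characteristic zero, the trace of a regular form is regular. So $\Tr_H\xi$ is a polynomial $(m+1)$-form. It is homogeneous of degree $m$, hence zero. Lemma~\ref{L:div} now gives $D^{k+1}\Theta=\Tr_H\rho$, and so
\begin{equation}\label{trace}
D^{k+1}\Theta(p)=\sum_{q\in K_0^{k+1},\ H(q)=p}\rho(q).
\end{equation}

If $F^i(q)=p$, then $\val s(q)\ge d^{-i}v_i(s)$ for every homogeneous $s$. This follows by induction on $i$ from Definition~\ref{D:chain}~(ii), since $s(q)$ is a root of the monic polynomial with coefficients $\pm e_l(s)(F(q))$. In particular, the points $q$ in~\eqref{trace} have coordinates of positive valuation, and $\val\rho(q)>\alpha$. This contradicts~\eqref{exact}. Hence $\fp=0$.
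\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:est}]
Extend $K$ to the fraction field of the group algebra $K[u^{\R}]$, with $\val\sum g_\lambda u^\lambda=\min(\val g_\lambda+\lambda)$ and $\partial_iu^\lambda=0$. This is again a test field. Replacing $p_i$ by $u^{-\tau a_i}p_i$ reduces us to the case $\tau=0$.

By embedded resolution, there is a projective birational morphism from a smooth variety $X'$ to affine space, which is an isomorphism over $\{Q\ne0\}$, such that the strict transform $Y'$ of $Y$ is smooth and the divisor of $Q|_{Y'}$ has simple normal crossing support. Let $I$ be the ideal sheaf of $Y'$. It agrees with $\fp\mathcal O_{X'}$ where $Q\ne0$, so $Q^NI\subset\fp\mathcal O_{X'}$ for some $N$.

Cover $Y'$ by finitely many affine open subsets of $X'$, each carrying functions $y_0,\dots,y_m$ that restrict to \'etale coordinates on $Y'$, such that
\[
Q\equiv g_1\prod y_i^{n_i}\pmod I,\qquad
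\Theta\equiv Q\,g_2\,dy_0\wedge\dots\wedge dy_m\pmod{I,\,dI}.
\]
Here $g_1,g_2$ are regular and $g_1$ does not vanish on $Y'$. The second congruence expresses the regularity of $\eta$. Choose $\gamma\le1/(2N+4)$ such that $\gamma n_i\le1$ for all the exponents $n_i$ that occur.

Put $e=\val Q(p)$ and $e'=\min_l\val h_l(p)$. If $e'\le(N+2)e$, then $\val\Theta(p)\ge\val P(p)\ge e/2\ge\gamma e'$. Otherwise, lift $p$ to a point of $X'$ over the valuation ring of $K$. Then $\val I(p)\ge e'-Ne>2e\ge0$, so the center of $p$ lies on $Y'$. The first congruence gives $e=\sum n_i\val y_i(p)$. The second gives
\[
\val\Theta(p)\ge\min\Bigl\{e+\sum_i\val y_i(p),\,2e\Bigr\}\ge(1+\gamma)e.\qedhere
\]
\end{proof}

\section{The exceptional cone}\label{S:cone}

\subsection{Adapted coordinates}

Let $H$ be nondegenerate of degree $D\ge2$. Let $\Sigma(H)$ be the set of monomial valuations $v$ on $\C[z]$, with arbitrary real weights, such that $v(s\circ H)\ge Dv(s)$ for all $s$.

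Fix coordinates. We say that a monomial $z^\mu$ in the $i$th component has \emph{exponent} $\chi$, where $\chi_l=\mu_l-D\delta_{il}$. Let $X(H)$ be the set of exponents occurring in $H$. Then $v_a\in\Sigma(H)$ if and only if $a$ lies in the convex cone
\[
\cC(H)=\{a:\langle\chi,a\rangle\ge0\text{ for all }\chi\in X(H)\}.
\]
This cone contains $\R\one$. It is stable under coordinatewise maximum, because $\mu\ge0$. Put
\[
H^{[a]}(z)=e^{Da}H(e^{-a}z).
\]
This operation multiplies the terms of exponent $\chi$ by $e^{-\langle\chi,a\rangle}$. For $a\in\cC(H)$, the initial part $\ini_aH=\lim_{t\to+\infty}H^{[ta]}$ is nondegenerate by Lemma~\ref{L:res}, and $\ini_a(H^n)=(\ini_aH)^n$.

\begin{Prop}\label{P:coord}
There are linear coordinates in which $\Sigma(H)=\{v_a:a\in\cC(H)\}$.
\end{Prop}

We call such coordinates \emph{adapted to $H$}. They are found by a normalization of Poincar\'e--Dulac type.

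\begin{proof}
Choose $v=v_a\in\Sigma(H)$ with the largest possible number $s$ of distinct weights $b_1<\dots<b_s$. Group the coordinates into blocks according to their weights, and identify the vectors that are constant on blocks with $\R^s$. The vectors $\pm\one$ and $\max(a,b_j\one)$ lie in $\cC(H)$ and span $\R^s$. So, after moving $a$ slightly in $\cC(H)\cap\R^s$, we may assume that the $b_j$ are linearly independent over $\Q$.

Call the restriction of $\langle\chi,\cdot\rangle$ to $\R^s$ the \emph{type} of a term of exponent $\chi$. Types are totally ordered by their values at $a$. The types in $H$ are nonnegative, and the part of type zero is $H^\circ=\ini_aH$.

A \emph{root} is a type $\alpha:x\mapsto x_l-x_j$ with $l>j$. Let $\fn_\alpha$ be the space of matrices supported in the rows of block $j$ and the columns of block $l$, and let $\fn=\bigoplus\fn_\alpha$. Up to linear changes within blocks, the coordinate systems in which $v$ is monomial are the systems $(1+A)z$ with $A\in\fn$. If $\alpha$ is the smallest root with $A_\alpha\ne0$, then
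\begin{equation}\label{dulac}
(1+A)\circ H\circ(1+A)^{-1}=H-dH^\circ(z)\cdot A_\alpha z+(\text{terms of type}>\alpha).
\end{equation}
Indeed, composing on the left with $A_\alpha$ raises types by $D\alpha>\alpha$. The linear map $A_\alpha\mapsto dH^\circ(z)\cdot A_\alpha z$ is injective, since $JH^\circ\not\equiv0$. Fix a complement of its image in the space of maps of degree $D$ and type $\alpha$. Call one of the systems $(1+A)z$ \emph{normal} if, for every root $\alpha$, the part of $H$ of type $\alpha$ lies in this complement.

By~\eqref{dulac} there is at most one normal system. It can be reached from any of the systems by successive changes $1+A_\alpha$, with the roots taken in increasing order. The change at $\alpha$ is nontrivial only if the type $\alpha$ occurs in the current expression of $H$.

Now let $v'\in\Sigma(H)$. Take coordinates in which $v=v_a$ and $v'=v_{a'}$. Since $a+\e a'\in\cC(H)$ for $\e>0$, the maximality of $s$ forces $a'$ to be constant on blocks. So we may assume that these coordinates are among the systems $(1+A)z$. Every type occurring in $H$ is nonnegative at $a'$, and a change $1+A_\alpha$ with $\alpha(a')\ge0$ preserves the equality $v'=v_{a'}$. This equality therefore persists throughout the normalization, and holds in the normal system.
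\end{proof}

\subsection{The functions $G_i$}

\begin{Prop}\label{P:G}
Let $r$ be a positive multiple of $r_0$. Use coordinates adapted to $F^r$, and put $\cC=\cC(F^r)$.
\begin{itemize}
\item[(1)] The limits $G_i=\lim_nL^{rn}\log|z_i|\in\cP$ exist in $L^1_{\rm loc}$, and $-\bG\in\cC$ almost everywhere. For every homogeneous polynomial $s\ne0$ we have $L^{rn}\log|s|\to-v_{-\bG}(s)$ in $L^1_{\rm loc}$.
\item[(2)] We have $\max_iG_i=G$, and $|\max_i(G_i+a_i)-N_a|\le c$ uniformly in $a\in\cC$.
\item[(3)] There is a permutation $\sigma$ such that $\sigma\cC=\cC$ and $v_a(F_i)=d\,a_{\sigma(i)}$ for all $a\in\cC$. Moreover $\bG\circ F=d\,\sigma\bG$.
\end{itemize}
\end{Prop}

\begin{proof}
For $a\in\cC$, Lemma~\ref{L:res} shows that $L^{rn}N_{d^{rn}a}$ converges uniformly to a function $G^a\in\cP$, and stays within $c$ of $N_a$. Since $\psi_U(-a)=\sup(U-N_a)$, it follows that
\begin{equation}\label{psi}
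\psi_{L^{rn}U}(-a)=d^{-rn}\psi_U(-d^{rn}a)+O(1),
\end{equation}
uniformly in $U\in\cP$, $a\in\cC$ and $n$.

Take a subsequence along which $L^{rn}\log|z_i|\to G_i$ and $L^{rn}\log|s|\to u$. Then $\max_i(G_i+a_i)=G^a$ for all $a\in\cC$. This holds everywhere, since both sides are psh. Choose $\Bbbk$ to contain the coefficients of $F$ and $s$. By Proposition~\ref{P:chain}, almost every $z\in\Omega$ gives a chain with $v_0(z_i)=-G_i(z)$ and $v_0(s)=-u(z)$. By Theorem~\ref{T:mono} and Corollary~\ref{C:per}, each $v_j$, extended monomially to $\C[z]$, lies in $\Sigma(F^r)$. Hence $-\bG(z)\in\cC$ and $v_0=v_{-\bG(z)}$.

If $\bG'$ comes from another subsequence, we take $a=-\bG(z)$ and find
\[
\max_i(G'_i(z)-G_i(z))=G^a(z)=0.
\]
By symmetry $\bG'=\bG$ almost everywhere on $\Omega$. With homogeneity, this proves (1) and (2).

For (3), put $\Phi_i(a)=d^{-1}v_a(F_i)$. Let $\cC_0$ be the set of $a\in\cC$ such that $\Phi(a)$ lies in $\cC$ and is a rearrangement of $a$. This set is closed, and invariant under positive scaling and translation by $\R\one$. In the chain above, $v_r=v_0=v_a$ with $a=-\bG(z)$, so $v_{r-1}=v_{\Phi(a)}$. By Corollary~\ref{C:per}, $-\bG\in\cC_0$ almost everywhere.

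By~\eqref{psi} with $U=\log|z_i|$, the functions $G_i(e^{-a}z)+a_i$, for $a\in\cC$, lie in a compact subset of $\cP$. So $|\bG+a|\le c$ on a set of positive measure, and every $a\in\cC$ is within distance $c$ of $\cC_0$. Applying this to $ta$ with $t\to\infty$ gives $\cC_0=\cC$.

The $\Phi_i$ are concave and their sum is linear on $\cC$, so each of them is linear on $\cC$. For some permutation $\sigma$, the equality $\Phi(a)=\sigma a$ holds on a nonempty relatively open subset of $\cC$. It therefore holds on all of $\cC$. Finally, (1) with $s=F_i$ gives $G_i\circ F=d\,G_{\sigma(i)}$.
\end{proof}

By (3), applied with $r=nr_0$, we have $\Sigma(F^n)\subset\Sigma(F^{nr_0})\subset\Sigma(F^{(k+1)!})$ for every $n\ge1$. From now on we fix $r=(k+1)!\,r_0$, coordinates adapted to $F^r$, and the resulting $\cC$, $\sigma$ and $\bG$. Thus $\sigma^r$ is the identity, and
\begin{equation}\label{alln}
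\Sigma(F^n)\subset\{v_a:a\in\cC\}\qquad\text{for all }n\ge1.
\end{equation}
We call $\cC$ the \emph{exceptional cone}.

\section{Multiplicity of the rescaled Jacobian}\label{S:jac}

Favre and Jonsson~\cite{FJ1} showed that, off the exceptional set in $\PP^2$, the multiplicity of $Jf^n$ grows exponentially more slowly than $d^n$. We need a version of this that is uniform after rescaling each point $z$ by $e^{-\bG(z)}$.

Put $H=F^r$, $D=d^r$ and $X=X(H)$. For $t\in[0,1]^X$, let $H_t$ be obtained from $H$ by multiplying the terms of exponent $\chi$ by $t_\chi$. Then $H^{[a]}=H_{t(a)}$, where $t(a)_\chi=e^{-\langle\chi,a\rangle}$. Let $\cX$ be the closure of
\[
\{(t(a),e^az):z\in\C^{k+1},\ a=-\bG(z)\in\cC\}.
\]
By Proposition~\ref{P:G}~(2), $\cX$ is a compact subset of $[0,1]^X\times(\C^{k+1}\setminus\{0\})$. Since $\bG\circ H=D\bG$, it is invariant under the continuous map $(t,Z)\mapsto(t^D,H_t(Z))$. Define
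\[
\kappa_n(t,Z)=1+\ord_ZJ\bigl(H_{t^{D^{n-1}}}\circ\dots\circ H_{t^D}\circ H_t\bigr).
\]

\begin{Prop}\label{P:jac}
For all large $n$ we have $\kappa_n<D^n$ on $\cX$.
\end{Prop}

\begin{Lemma}\label{L:point}
For each $(t,Z)\in\cX$ there is $n\ge1$ with $\kappa_n(t,Z)<D^n$.
\end{Lemma}

\begin{proof}[Proof of Proposition~\ref{P:jac}]
Let $g$ be a germ of map at $x$ with $Jg\not\equiv0$, and $s$ a germ of function at $g(x)$. Cramer's rule gives $\ord_x((\partial_is)\circ g)\ge\ord_x(s\circ g)-1-\ord_xJg$. By induction on the order of $s$,
\[
\ord_x(s\circ g)\le(1+\ord_xJg)\ord_{g(x)}s.
\]
Hence $\kappa_n$ is a submultiplicative cocycle on $\cX$, as in~\cite{FJ1,Pa}. It is also upper semicontinuous. By Lemma~\ref{L:point}, there are $\lambda\in(1,D)$ and a finite open cover of $\cX$ such that, on each member, $\kappa_n\le\lambda^n$ for some $n\ge1$. Cutting orbits into segments accordingly gives $\kappa_n\le c\lambda^n$ on $\cX$ for all $n$.
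\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:point}]
Write $(t,Z)=\lim_l(t(a^l),e^{a^l}z^l)$ with $a^l=-\bG(z^l)\in\cC$. Let $X_0=\{\chi:t_\chi>0\}$. The orthogonal projections $b^l$ of $a^l$ onto the span of $X_0$ converge to some $b$. For a fixed large $l$, the vector $a^*=a^l-b^l$ is orthogonal to $X_0$ and positive on $X\setminus X_0$. Thus $a^*\in\cC$, and $H_t=H'^{[b]}$ with $H'=\ini_{a^*}H$. It follows that
\[
\kappa_n(t,Z)=1+\ord_{Z'}JH'^n,\qquad Z'=e^{-b}Z.
\]
We are going to apply Proposition~\ref{P:G} to $H'$.

$\bullet$ \emph{Every $v'\in\Sigma(H'^n)$ has the form $v_{a'}$ in our coordinates, with $\langle\chi,a'\rangle\ge0$ for $\chi\in X_0$.}

Both $v_{a^*}$ and $v_{-a^*}$ lie in $\Sigma(H'^n)$. By Proposition~\ref{P:coord}, they and $v'$ are monomial in common coordinates $z'_i$. The numbers $v_{a^*}(z_i')+v_{-a^*}(z'_i)$ are nonpositive and have sum zero. So each $z'_i$ is homogeneous for the weights $a^*$. Since $H'^n=\ini_{a^*}(H^n)$, the valuation with weights $v_{a^*}(z_i')+\e v'(z_i')$ in the coordinates $z'$ lies in $\Sigma(H^n)$ for small $\e>0$. By~\eqref{alln}, it equals $v_{a''}$ for some $a''\in\cC$. Comparing the two on each $a^*$-weight space of linear forms gives $v'=v_{a'}$ with $a'=(a''-a^*)/\e$, as claimed.

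Our coordinates are thus adapted to all iterates of $H'$. Let $\cC'$ and $\bG'$ be given by Proposition~\ref{P:G} for $H'$.

$\bullet$ \emph{The map $\bG'$ is essentially bounded near $Z'$.}

Suppose not. Then there are points $y^l\to Z'$ such that the vectors $-\bG'(y^l)$ lie in $\cC'$ and tend to infinity. These vectors are bounded below, and $|e^{-\bG'(y^l)}y^l|\le c$ by Proposition~\ref{P:G}~(2). A limit direction $a'\in\cC'$ therefore satisfies $a'\ge0$, $a'\ne0$, and $Z_i=0$ whenever $a'_i>0$.

Fix $M>0$. For large $l$ we have $a^l+Ma'\in\cC$, because $a'$ is nonnegative on $X_0$ and $\langle\chi,a^l\rangle\to\infty$ for $\chi\notin X_0$. Proposition~\ref{P:G}~(2), applied to $F$ at the point $z^l$, gives
\[
M\max_ia'_i\le N_{Ma'}(e^{a^l}z^l)+c\longrightarrow\log|Z|+c.
\]
This is false for large $M$.

$\bullet$ Finally, let $H''$ be an iterate of $H'$, of degree $D''$, along which the convergence in Proposition~\ref{P:G}~(1) holds. By~\eqref{jac},
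\[
D''^{-n}\log|JH''^n|\longrightarrow-(D''-1)^{-1}v_{-\bG'}(JH'')\quad\text{in }L^1_{\rm loc}.
\]
The limit is essentially bounded near $Z'$. Upper semicontinuity of Lelong numbers gives $\ord_{Z'}JH''^n=o(D''^n)$, and the lemma follows.
\end{proof}

\section{Weighted volume estimates}\label{S:vol}

Consider the measure
\[
dm=c_0\,(1+|\bG|)^{-k-2}\,e^{-2\sum G_i}\,dV
\]
on $\C^{k+1}$. For $a\in\cC$, let $B_a$ be the set of points $e^az$ with $-\bG(z)\in\cC$ and $|\bG(z)+a|\le1$. By Proposition~\ref{P:G}~(2), the sets $B_a$ lie in a fixed ball. Summing over a maximal $1$-separated subset of $\cC$, we obtain
\begin{equation}\label{boxes}
\int g\,dm\le c\,\sup_{a\in\cC}\int_{B_a}g(e^{-a}Z)\,dV(Z)\qquad\text{for all measurable }g\ge0.
\end{equation}
In particular $m$ is finite, and we choose $c_0$ so that it has mass one. On bounded sets $m$ dominates a positive multiple of $dV$, since the $G_i$ are bounded above there.

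\begin{Thm}\label{T:vol}
There are $\lambda\in(1,d)$ and $c>0$ such that, for every measurable function $h$ that is bounded below and every $n\ge0$,
\[
\int h\circ F^n\,dm\le c\lambda^n+\log\int e^h\,dm.
\]
\end{Thm}

\begin{proof}
Put $\Delta_n=(d^n-1)\sum_iG_i-\log|JF^n|$ and $E_n=\int\Delta_n\,dm$. Then $\Delta_{n+l}=\Delta_n+\Delta_l\circ F^n$. For $a\in\cC$, let $F_{n,a}(Z)=e^{d^n\sigma^na}F^n(e^{-a}Z)$. For fixed $n$ these maps have bounded coefficients, and
\begin{equation}\label{delta}
\Delta_n(e^{-a}Z)=-\log|JF_{n,a}(Z)|+O(1)\qquad\text{on }B_a,
\end{equation}
uniformly in $a$. In particular $\Delta_1\ge-c$ almost everywhere.

The pull-back of $m$ as a volume form satisfies $F^{n*}m\ge d^{-n(k+2)}e^{-2\Delta_n}m$. Hence
\[
\int e^{h\circ F^n-2\Delta_n}\,dm\le d^{\,n(2k+3)}\int e^h\,dm.
\]
If $E_n<\infty$, Jensen's inequality gives
\begin{equation}\label{jensen}
\int h\circ F^n\,dm\le2E_n+cn+\log\int e^h\,dm.
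\end{equation}
It remains to show that $E_n\le c\lambda^n$.

By Proposition~\ref{P:jac}, there is a positive multiple $N$ of $r$ with $\kappa_{N/r}<d^N$ on $\cX$. Consider the closure of the set of pairs $(F_{N,a},Z)$ with $a\in\cC$ and $Z\in B_a$. It is compact, and each of its elements comes from a point of $\cX$ by diagonal rescaling of source and target. At each of its elements, the Jacobian therefore vanishes to order at most $d^N-2$.

Choose $\e>0$ with $d^N-2<2/\e<d^N-1$. The Weierstrass preparation theorem with parameters and H\"older's inequality show that $\int_{B_a}|JF_{N,a}|^{-\e}dV$ is bounded independently of $a$. By~\eqref{boxes} and~\eqref{delta}, $\int e^{\e\Delta_N}dm<\infty$. Taking $h=\e\Delta_N$ in~\eqref{jensen}, we get by induction on $q$
\[
E_{(q+1)N}\le(1+2/\e)E_{qN}+c(q+1)<\infty.
\]
Thus $E_{qN}\le c\lambda^{qN}$, where $\lambda^N=1+2/\e<d^N$. Since $\Delta_1\ge-c$, we have $E_n\le E_{qN}+c$ for $qN-N<n\le qN$.
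\end{proof}

\section{Proofs of the theorems and their corollaries}\label{S:proof}

\begin{proof}[Proof of Theorem~A]
Given $U\in\cP$, put $h=\psi_U(\bG)-U$. All constants below are independent of $U$. Proposition~\ref{P:G}~(2) with $a=-\bG(z)$ gives $\log|z_i|\le G_i(z)+c$. Hence $h\ge-c$ almost everywhere.

For $a\in\cC$, the function $U_a(Z)=U(e^{-a}Z)-\psi_U(-a)$ belongs to $\cP$ and has maximum zero on the unit polydisc. Such functions form a compact family. By uniform exponential integrability of compact families of psh functions, there is $\e>0$ such that the integrals of $e^{-\e U_a}$ over a fixed ball are uniformly bounded. On $B_a$ we have $h(e^{-a}Z)\le1-U_a(Z)$. So~\eqref{boxes} gives $\int e^{\e h}dm\le c$.

Theorem~\ref{T:vol} now yields $\int|h\circ F^n|\,dm\le c\lambda^n$. Since
\[
h\circ F^n=\psi_U(d^n\sigma^n\bG)-U\circ F^n,
\]
this is~\eqref{main} with $\theta=\lambda/d$. Finally, $d^{-n}\psi_U(d^n\sigma^l\bG)\to\Psi_U(\sigma^l\bG)$ in $L^1_{\rm loc}$ by dominated convergence, because $\psi_U$ is Lipschitz.
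\end{proof}

\begin{proof}[Proof of Corollary~D]
Let $U_\infty=\lim L^{rn}U=\Psi_U(\bG)$. Letting $n\to\infty$ in~\eqref{psi} gives $\psi_{U_\infty}=\Psi_U+O(1)$ on $-\cC$. Hence $\Psi_{U_\infty}=\Psi_U$ on $-\cC$, so the current $\lim S_{rn}$ determines $\Psi_U$ on $-\cC$. Conversely, this restriction determines all the limits in Theorem~A, since $\sigma^l\bG\in-\cC$ almost everywhere. This proves (i). Assertion (ii) follows on taking $U'(z)=U(\sigma z)$, for which $\Psi_{U'}=\Psi_U\circ\sigma$.

Suppose that $f^*S=d\,S$. Then all the functions $\Psi_U(\sigma^l\bG)$ coincide, and they are potentials of $S$. The function $\max_l\Psi_U\circ\sigma^l$ is convex, positively homogeneous, nondecreasing and $\sigma$-invariant, and it commutes with the addition of constants. It is therefore the support function of a set $\Gamma$ as in the statement. Conversely, such a set $\Gamma$ defines an element of $\cP$ that is fixed by $L$.
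\end{proof}

\begin{proof}[Proof of Theorem~A']
For $a\in\cC\setminus\{0\}$ with $\min a_i=0$, put $I=\{i:a_i>0\}$ and
\[
\Lambda_a=\{[z]\in\PP^k:z_i=0\text{ for }i\in I\}.
\]
Since $\Psi_G(x)=\max x_i$, Corollary~D~(i) shows that $S_n\to T$ if and only if $\Psi_U(-a)=0$ for all such $a$.

Let $\one_I$ be the indicator vector of $I$. The number $-\Psi_U(-\one_I)$ is the largest $\nu$ such that $U\le\nu\log\max_{i\in I}|z_i|+O(1)$ on the unit polydisc. By the three circles theorem, it equals $\nu(\Lambda_a,S)$. The vector $a$ lies between two positive multiples of $\one_I$. Hence $\Psi_U(-a)=0$ if and only if $\nu(\Lambda_a,S)=0$.

Let $\cE$ be the family of minimal subspaces among the $\Lambda_a$. Generic Lelong numbers do not decrease on passing to a subspace, so (1) and (2) are equivalent. If $\Lambda_a$ meets $\Lambda_{a'}$, their intersection is $\Lambda_{a+a'}$. The members of $\cE$ are therefore pairwise disjoint coordinate subspaces, and there are at most $k+1$ of them.

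Finally, $[z]\in\Lambda_a$ if and only if $N_{ta}(z)$ stays bounded as $t\to+\infty$. Lemma~\ref{L:res} gives $|N_{dt\sigma a}\circ F-dN_{ta}|\le c$. Hence $f^{-1}\Lambda_{\sigma a}=\Lambda_a$, and $f^{-1}$ permutes $\cE$.
\end{proof}

\begin{proof}[Proof of Corollary~B]
By~\eqref{cauchy}, $\psi_U-\Psi_U$ is bounded when $U$ is a potential of $[V]/\deg V$. Apply~\eqref{main} and Theorem~A'.
\end{proof}

\begin{proof}[Proof of Corollary~C]
Each member of $\cE$ lies in a hyperplane. So, by Theorem~A', we have $S_n\to T$ for all $S$ exactly when $\cE=\emptyset$, that is, when $\cC=\R\one$.

If $a\in\cC$ is nonconstant, take its maximum with $b\one$, where $b$ is the second largest of its distinct entries. This shows that $\one_I\in\cC$ for some nonempty proper subset $I$. In other words, the components $(F^r)_i$ with $i\in I$ depend only on the variables $z_i$ with $i\in I$. Conversely, if some iterate has this form in some coordinates, then $\cC\ne\R\one$ by~\eqref{alln}.
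\end{proof}

\begin{Example}
For $F_i=z_{\sigma(i)}^d$ we have $\cC=\R^{k+1}$ and $G_i=\log|z_i|$, and $\cE$ consists of the $k+1$ coordinate points. So every permutation occurs, and the bound on $\#\cE$ is sharp. If $U$ depends only on the $|z_i|$, the left side of~\eqref{main} vanishes, while $t^{-1}\psi_U(tx)$ may converge arbitrarily slowly. Thus $\psi_U$ cannot be replaced by $\Psi_U$ in~\eqref{main}.
\end{Example}

\begin{Remark}
Let $k=2$. Theorem~A' of~\cite{FJ1} assumes that each point $p\in\cE_2$ is a homogeneous point or lies on a totally invariant curve. This always holds for an iterate of $f$. Indeed, $p$ is periodic with asymptotic attraction rate $d$, so by~\cite[Theorem~A]{FJ2} the map $f^n$ vanishes at $p$ to order at least $c\,d^n$ with $c>0$. Thus no line through $p$ equidistributes, and Corollary~B gives $\{p\}\in\cE$. After renumbering, $\{p\}=\Lambda_a$ with $a=(0,a_1,a_2)$ and $0<a_1\le a_2$. If $a_1=a_2$, then $f^r$ preserves the pencil of lines through $p$. If $a_1<a_2$, then $(0,0,1)\in\cC$, and the line $\{z_2=0\}$ through $p$ is totally invariant under $f^r$.
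\end{Remark}

\end{document}
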